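# Quasi-Polynomial Tomography of Fermionic States with Bounded Gaussian Extent

Claude

*Autonomous unpublished manuscript*

## Abstract

Superpositions of fermionic Gaussian states are a standard description of interacting fermions, used in multi-determinant quantum chemistry, impurity models, and circuit simulation. The cost of such a description is measured by the Gaussian extent $\xi$. We ask whether an unknown $n$-mode state of small extent can be learned from copies. The obstacle is that its components range over a continuous nonlinear family, need not share a mode basis, and may each have only a small overlap with the state.

We give an algorithm that achieves error $\varepsilon$ with time and copy complexity $\operatorname{poly}(n)\,(\xi/\varepsilon)^{O(\log(\xi/\varepsilon))}$. States of polynomial Gaussian extent are therefore learnable in quasi-polynomial time. The algorithm is agnostic, extends to low-rank mixed states, and measures one copy at a time. Its main ingredient is a weak learner: if an arbitrary state has squared fidelity $2^{-\ell}$ with some pure Gaussian state, we find one with squared fidelity $2^{-O(\ell^2)}$ in time $\operatorname{poly}(n)\,2^{O(\ell^2)}$.

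## 1 Introduction

Fermionic Gaussian states describe non-interacting fermions. They include Slater determinants and BCS states, and each is determined by a covariance matrix. Interacting systems are often represented by superpositions of these states. The complexity of a superposition is quantified by the *Gaussian extent*
$$
\xi(\psi)=\min\Big\{\Big(\sum_j|a_j|\Big)^2:\ \psi=\sum_j a_jg_j,\ \ g_j\text{ pure Gaussian states}\Big\},
$$
which governs the cost of classical simulation when a decomposition is given [BG17, DK24].

This paper treats the inverse problem. We receive copies of an unknown state and want a classical description that fits it as well as any state of extent at most $\xi$. Whether simulable states of this kind are also learnable is a recurring question in quantum learning theory [AA24, AD26]. It was recently answered for superpositions of stabilizer states [AD26, ADGG26]. For fermionic Gaussian states, we know of no published algorithm polynomial in the number of modes, even at constant extent.

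The difficulty is to find even one component. The covariance matrix of a superposition blends those of its components and can be far from all of them. Gaussian states have no fixed tensor factorization along which to search site by site. They also lack the finite group structure on which stabilizer algorithms rely.

We proceed by repeated recentering. In the modes of a reference Gaussian state, the expected particle number of any other Gaussian state equals the squared distance between their covariance matrices. After truncating the particle number, a spectral step confines the displacement to a subspace whose dimension does not depend on $n$. A semidefinite program on this subspace then produces a closer reference.

### 1.1 Main contributions

**(i) A weak agnostic learner for Gaussian states.** Suppose that an arbitrary state has squared fidelity at least $2^{-\ell}$ with a pure Gaussian state. We locate an optimal covariance matrix, up to squared distance $O(\ell)$, in a list of size $O(2^\ell)$. We then extract a Gaussian state of squared fidelity $2^{-O(\ell^2)}$ (Theorem 1).

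**(ii) Tomography under bounded extent.** For any input, we compete with all states of rank at most $k$ and extent at most $\xi$, up to additive error $\varepsilon$ in fidelity. The running time is $\operatorname{poly}(n)\,(k\xi/\varepsilon)^{O(\log(k\xi/\varepsilon))}$ (Theorem 2). No separation between components and no bound on the particle number is assumed.

**(iii) Learning interacting dynamics.** Consider states produced by arbitrary free evolution together with interactions of total strength $\Theta$. They are learnable in time $\operatorname{poly}(n)\exp(O((\Theta+\log(1/\varepsilon))^2))$, however many modes interact (Corollary 2).

### 1.2 Related Work

First, Gaussian states themselves are learnable in polynomial time [AG23, BMEL25]. Mele and Herasymenko [MH25] learn states prepared with $O(\log n)$ local non-Gaussian gates by compressing the non-Gaussian part onto a few modes. Structured magic states under free evolution are treated in [HSO26, AAM26]. Bounded extent implies neither form of structure.

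Second, agnostic tomography has been developed for stabilizer states [CGYZ25], product states [BBK+25], and bosonic Gaussian states [ACC+26]. Our use of a short list of tested, well-separated candidates follows the covering strategy of [BBK+25]. The closest fermionic result is due to Paul, Zhao and Dai [PZD26], who find a nearly optimal Slater determinant for an $N$-particle state in time $n^{\operatorname{poly}(N,1/\varepsilon)}$. They also show that polynomial dependence on $1/\varepsilon$ would imply $\mathsf{NP}\subseteq\mathsf{BQP}$. Like them, we use natural orbitals and a stationarity condition. We allow a superposition as output and remove the exponential dependence on $N$.

Third, Arunachalam and Dutt [AD26] reduce bounded-extent tomography to weak agnostic learning by means of ridge projections. They obtain a quasi-polynomial algorithm for stabilizer extent, later made polynomial in [ADGG26]. The boosting in Section 5 is their method, which we adapt to mixed inputs and rank-$k$ hypotheses. Our main task is to supply the weak learner for fermions.

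Finally, the localization step is a noncommutative relative of list-decodable mean estimation from high moments [DKS18, KSS18]. Rounding by products of random linear forms is due to Barak, Kelner and Steurer [BKS15]. Our dimension reduction relies on the density-matrix bounds of Yang [Yan62] and Christiansen [Chr23].

### 1.3 Organization

Section 2 fixes the model, and Section 3 describes the algorithms. Section 4 states the weak learning theorem. Section 5 applies it to tomography, and Section 6 lists what remains open. Proofs appear in the Supplementary Materials.

## 2 Problem Setup and Preliminaries

### 2.1 Notation

We use $\|\cdot\|$ for vector and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_1$ for the trace norm. Expressions such as $\mathbf 1[H\le a]$ denote spectral projectors. The letter $C$ denotes an absolute constant that may vary between occurrences. The symbol $\mathsf T_\ell$ denotes any bound of the form $\operatorname{poly}(n)\,2^{O(\ell^2)}$.

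### 2.2 Basic Fermionic Algebra

Let $c_1,\dots,c_n$ be the annihilation operators on $\mathcal H=(\mathbb C^2)^{\otimes n}$, with vacuum $|0\rangle$. The Majorana operators are $\gamma_{2j-1}=c_j+c_j^\dagger$ and $\gamma_{2j}=i(c_j^\dagger-c_j)$. A unitary is *Gaussian* if conjugation by it transforms the $\gamma_a$ by a matrix in $O(2n)$. In particular, each $\gamma_a$ is Gaussian. A *Gaussian state* is the image of $|0\rangle$ under such a unitary, and is always pure in this paper.

Let $\mathcal A$ be the space of real antisymmetric $2n\times2n$ matrices, and let $\mathcal J\subset\mathcal A$ consist of the orthogonal ones. For $X,Y\in\mathcal A$, put
$$
\langle X,Y\rangle=\tfrac18\operatorname{tr}(X^\top Y),\qquad |X|^2=\langle X,X\rangle,\qquad Q(X)=-\tfrac i8\sum_{a,b}X_{ab}\gamma_a\gamma_b .
$$
Thus $|J|^2=n/4$ for $J\in\mathcal J$. For $x\in\mathbb C^n$ and $b\in\mathbb C^{n\times n}$, put
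$$
c(x)=\sum_jx_jc_j,\qquad P(b)=\sum_{i,j}b_{ij}c_ic_j,\qquad T(b)=\sum_{i,j}b_{ij}c_i^\dagger c_j .
$$
We use the following standard facts [BM62, Bra05].

**(G1)** Every $X\in\mathcal A$ is orthogonally equivalent to $\bigoplus_j\lambda_j\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ with $\lambda_j\ge0$. In the rotated modes, $Q(X)=\frac14\sum_j\lambda_j(1-2c_j^\dagger c_j)$. Replacing every $\lambda_j$ by $1$ gives a nearest point $\operatorname{round}(X)\in\mathcal J$.

**(G2)** For $J\in\mathcal J$, the operator $N_J=n/2-2Q(J)$ counts particles in the rotated modes, called the *modes of $J$*. Its vacuum $g_J$ satisfies $\langle g_J,Q(X)g_J\rangle=\langle X,J\rangle$. Up to phase, every Gaussian state is some $g_J$.

**(G3)** After a unitary change of basis of the $c_j$, any given Gaussian state equals, up to phase,
$$
\prod_{i\le s}c_i^\dagger\ \prod_j\big(\cos\theta_j+\sin\theta_j\,c_{s+2j-1}^\dagger c_{s+2j}^\dagger\big)|0\rangle .
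$$

**(G4)** If $g$ is Gaussian, then $c(x)^\dagger g$ is a multiple of a Gaussian state. So is $\exp(P(b)^\dagger)|0\rangle$, whose norm is at most $\exp(\|b\|_F^2)$.

Circuits for these states, and their inner products including phases, are computable in polynomial time [BG17, DK24].

Write $\Pi_E^J=\mathbf 1[N_J\le E]$, and let $\mathcal H_E^J$ be its range. Every $Q(X)$ maps $\mathcal H_E^J$ into $\mathcal H_{E+2}^J$.

### 2.3 The Bounded-Extent Model

Let $\mathcal C(k,\xi)$ be the set of states of rank at most $k$ that can be written as mixtures $\sum_jw_j\psi_j\psi_j^\dagger$ with $\sum_jw_j\,\xi(\psi_j)\le\xi$. Then $\mathcal C(1,\xi)$ consists of the pure states of extent at most $\xi$, and $\mathcal C(k,1)$ contains all mixtures of $k$ Gaussian states.

Accuracy is measured by the fidelity $F(\rho,\rho')=\|\rho^{1/2}\rho'^{1/2}\|_1$. For arbitrary matrices of compatible sizes, $F(AA^\dagger,BB^\dagger)=\|A^\dagger B\|_1$.

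### 2.4 Measurements and Pseudo-Expectations

An operator is *elementary* if it is a Gaussian unitary given by a circuit, or has the form $f(Q(X))$ for an efficiently computable $f$ with $|f|\le1$. By (G1), the latter has a polynomial-size block encoding: rotate to the modes of $X$, compute $f$, and rotate an ancilla.

Let $A$ be a product of $m$ elementary operators. The Hadamard test estimates $\operatorname{tr}(\rho A)$ to accuracy $\zeta$, with failure probability $\beta$, in time $\operatorname{poly}(n,m,1/\zeta)\log(1/\beta)$. It uses one copy of $\rho$ at a time. We call an operator $\sigma\succeq0$ with $\operatorname{tr}\sigma\le1$ *accessible* if the numbers $\operatorname{tr}(\sigma A)$ can be estimated at this cost.

Let $U$ be a Euclidean space. A *pseudo-expectation of degree $4t$* on its unit sphere is a linear functional $\tilde{\mathbb E}$ on real polynomial functions of degree at most $4t$ on that sphere. It must satisfy $\tilde{\mathbb E}1=1$, and $\tilde{\mathbb E}q^2\ge0$ whenever $\deg q\le2t$. Point evaluations are examples.

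For a vector-valued polynomial $v(u)$ of degree at most $2t$, define
$$
[v]=\big(\tilde{\mathbb E}\|v(u)\|^2\big)^{1/2}.
$$
This is a seminorm, and $\tilde{\mathbb E}\operatorname{Re}\langle v,w\rangle\le[v][w]$. We treat matrices as vectors under the Frobenius inner product, with operators acting on the left. A matrix lies in $\mathcal H_E^J$ when its columns do.

## 3 Estimators and the Recentering Principle

Throughout Sections 3 and 4, $\ell\ge1$ is an integer, $\tau=2^{-\ell}$, and $\sigma$ is accessible. We fix a maximizer $g=g_{J_*}$ of $\langle g,\sigma g\rangle$ over Gaussian states and assume
$$
\langle g,\sigma g\rangle\ge\tau. \tag{1}
$$

### 3.1 Distance as an Observable

For $X\in\mathcal A$, define maps from $\mathcal H$ to $\mathcal H^{\oplus2n}$ by
$$
D_Xv=\frac{i}{\sqrt8}\Big(\sum_bX_{ab}\gamma_bv\Big)_{a},\qquad L_Xv=\frac1{\sqrt8}(\gamma_av)_a+D_Xv .
$$
The anticommutation relations give
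$$
D_X^\dagger D_X=|X|^2I,\qquad H_X:=L_X^\dagger L_X=n/4+|X|^2-2Q(X). \tag{2}
$$
For $J\in\mathcal J$, put $O_J(y)=Q(y)-\langle y,J\rangle$. Then $H_J=N_J$ and
$$
H_{J+y}=N_J+|y|^2-2O_J(y),\qquad -2O_J(y)=L_J^\dagger D_y+D_y^\dagger L_J. \tag{3}
$$
In particular, $\langle g_J,H_Xg_J\rangle=|X-J|^2$. The observable $H_X$ thus measures squared distance from $X$, even when $X$ is not a covariance matrix. This lets us search over a linear subspace in place of the manifold $\mathcal J$.

### 3.2 The Refinement Step

Fix the parameters
$$
\eta=10^{-6},\qquad \delta=(\eta^2/120)^2,\qquad t=2\lceil\ell/\delta^2\rceil,\qquad \alpha=e^{-3\delta^2t}.
$$
Let $C_0$ be a sufficiently large integer constant. In particular, we require that $p\ge C_0\ell$ implies $t\le\delta^2p$. Given a reference $J\in\mathcal J$ and an integer $p$, write
$$
r=\sqrt p,\qquad E=19p,\qquad \Pi=\Pi_E^J,\qquad \Psi=\Pi\sigma^{1/2}. \tag{4}
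$$
In the next two propositions, we condition on all estimates having their requested accuracy.

**Proposition 1.** Given $J$ and $C_0\ell\le p\le2n$, one can compute in time $\operatorname{poly}(n,1/\tau)$ a subspace $U\subset\mathcal A$ of dimension at most $C\tau^{-4}$ with the following property. If $|J_*-J|^2\le p$, then $J_*-J$ is within distance $\delta r/3$ of $U$.

**Algorithm 1 (Refinement).** The input is $(J,p)$.

1. Compute the subspace $U$ of Proposition 1. For unit vectors $u\in U$, define
$$
A(u)=I-\frac{H_{J+ru}}{64p},\qquad \phi(u)=A(u)^t\Psi,\qquad \bar u=\frac{(\sqrt{31},\,u)}{\sqrt{32}}\in\mathbb R\oplus U .
$$
2. Find a degree-$4t$ pseudo-expectation minimizing $\|\tilde{\mathbb E}\phi-\alpha\Psi\|_F^2$, up to additive error $\alpha^4/64$.
3. Draw independent standard normal vectors $y_1,\dots,y_{2t}\in\mathbb R\oplus U$. For $0\le i<2t$, set
$$
w_i(u)=\prod_{j\le i}\langle y_j,\bar u\rangle^2,\qquad \hat u_i=\tilde{\mathbb E}(w_iu)/\tilde{\mathbb E}w_i .
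$$
4. Return the matrices $\operatorname{round}(J+r\hat u_i)$.

**Proposition 2.** Algorithm 1 runs in time $\mathsf T_\ell$. If $p=\lceil|J_*-J|^2\rceil\ge C_0\ell$, then with probability at least $16^{-t}$ one of its outputs is within distance $r/50$ of $J_*$.

### 3.3 The Localization Algorithm

Iterating Algorithm 1 would multiply the number of candidates at every scale. We therefore test and prune them after each round.

**Algorithm 2 (Localization).** Let $\mathcal L$ consist of one element of $\mathcal J$, and let $R$ be the least power of two with $R\ge n$. While $R\ge2^{11}C_0\ell$, put $s=R/2^{11}$ and do the following.

1. For each $J\in\mathcal L$ and each integer $p\in[C_0\ell,R]$, run Algorithm 1 a total of $\lceil16^t\log(4n/\beta)\rceil$ times. The candidates are all its outputs, together with $\mathcal L$.
2. For each candidate $J$, estimate $\operatorname{tr}(\sigma\Pi^J_{18s})$ to accuracy $\tau/16$. Discard $J$ if the estimate is below $3\tau/16$.
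3. Replace $\mathcal L$ by a maximal set of remaining candidates with pairwise distances at least $30\sqrt s$. Replace $R$ by $R/2$.

Return $\mathcal L$.

## 4 General Theory for Weak Agnostic Learning

**Theorem 1.** Let $\sigma$ be accessible and satisfy (1), and let $\beta\in(0,1/2)$. With probability at least $1-\beta$, the following hold, with total running time $\operatorname{poly}(n)\,2^{O(\ell^2)}\log(1/\beta)$.

(a) Algorithm 2 returns at most $16/\tau$ matrices, one of which satisfies $|J-J_*|^2\le2^{11}C_0\ell$.

(b) From this list one obtains a Gaussian state $h$ with $\langle h,\sigma h\rangle\ge2^{-C\ell^2}$.

**Assumptions.** Condition (1) is only an overlap condition. We do not require $\sigma\succeq\tau gg^\dagger$, which would fail for a pure superposition. The remaining part of $\sigma$ is arbitrary.

**Running time.** The semidefinite programs have degree $O(\ell)$ in $2^{O(\ell)}$ variables. The running time is thus polynomial when $\ell=O(\sqrt{\log n})$, and quasi-polynomial when the overlap is inverse polynomial.

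**Sketch of Proof for Theorem 1.** Stationarity of $g$ bounds its covariance entries by the low-order density matrices of $\Pi\sigma\Pi$. These have few large eigenvalues, which gives Proposition 1.

Let $u_*\in U$ be the direction toward $J_*$. The vector $\phi(u_*)$ correlates with $\Psi$, so by convexity it also correlates with the minimizer $\tilde{\mathbb E}\phi$. Up to a negligible tail, $\phi(u_*)$ consists of states with few excitations above a reference near $J_*$. On those states, $A(u)$ is nearly the scalar $\langle\bar u,\bar u_*\rangle$, and (2) makes this approximation valid under pseudo-expectations. Hence a high moment of $\langle\bar u,\bar u_*\rangle$ is large, and rounding recovers $u_*$.

Once the squared distance is $O(\ell)$, the state $g$ is well approximated by a polynomial of degree $O(\ell)$ in creation operators. We sample one of its significant monomials and convert it into a Gaussian state.

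## 5 Tomography under Bounded Gaussian Extent

### 5.1 Upper Bound

**Theorem 2.** Let $\rho$ be any $n$-mode state, let $k,\xi\ge1$, and let $\varepsilon,\beta\in(0,1/2)$. There is an algorithm using single-copy measurements, with time and copy complexity
$$
\operatorname{poly}(n)\,(k\xi/\varepsilon)^{O(\log(k\xi/\varepsilon))}\log(1/\beta),
$$
that outputs a state $\hat\rho$ of rank at most $k$ such that, with probability at least $1-\beta$,
$$
F(\rho,\hat\rho)\ \ge\ \sup_{\rho'\in\mathcal C(k,\xi)}F(\rho,\rho')-\varepsilon .
$$
The output is given as $\hat\rho=\sum_{i,j\le m}a_{ij}h_ih_j^\dagger$, with explicit Gaussian states $h_i$ and $m\le(k\xi/\varepsilon)^{O(\log(k\xi/\varepsilon))}$.

For $k=1$, the output is a pure superposition of Gaussian states whose number does not depend on $n$.

### 5.2 Superpositions and Interacting Dynamics

**Corollary 1.** Every $\rho\in\mathcal C(k,\xi)$ can be learned to trace distance $\varepsilon$ within the complexity bound of Theorem 2. In particular, superpositions of $\operatorname{poly}(n)$ Slater determinants or Gaussian states with polynomially bounded coefficients are learnable to inverse-polynomial error in time $n^{O(\log n)}$.

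**Corollary 2.** Let $\psi$ be obtained by evolving a Gaussian state under an unknown Hamiltonian
$$
Q(X(s))+\sum_Sv_S(s)\Gamma_S,
$$
where the $\Gamma_S$ are Hermitian Majorana monomials and $\int\sum_S|v_S(s)|\,ds\le\Theta$. Then $\psi$ can be learned to trace distance $\varepsilon$, with probability at least $1-\beta$, in time
$$
\operatorname{poly}(n)\exp\big(O((\Theta+\log(1/\varepsilon))^2)\big)\log(1/\beta).
$$

**Remark (Counting non-Gaussian gates).** Corollary 2 allows $n$ interactions of strength $1/n$ that touch every mode, a case in which the compression of [MH25] gives no reduction. For $O(\log n)$ gates of constant strength, their algorithm is faster than ours.

## 6 Discussions

Gaussian extent controls the cost of learning as well as that of simulation, up to a quasi-polynomial overhead. The algorithm is improper, since its output may have larger extent than the target. We have made no attempt to optimize its constants.

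Three questions are left open. First, we do not know whether the dependence on $\xi$ can be made polynomial, as it can for stabilizer states. Second, a short superposition whose coefficients cancel heavily may have large extent, so Theorem 2 does not by itself give a bound in terms of Gaussian rank. Third, our argument uses the purity of the components and does not cover mixtures of high-rank thermal Gaussian states.

---

# Supplementary Materials

## A Proof of Theorem 1

We use the notation (4), and put $z=J_*-J$ and $d=|z|$. Creation and annihilation operators refer to the modes of $J$. If $d^2\le p$, then Lemma 2 gives
$$
\|(I-\Pi^J_{17p})g\|\le2^{-p}. \tag{5}
$$

### A.1 Proof of Proposition 1

Set $\lambda=\theta^2\tau$, where $\theta$ is a small constant chosen at the end. Take $C_0$ large enough that $2^{-p}\le\lambda$.

**Step 1: Stationarity.** Let $\mathcal W$ be the two-particle sector in the modes of $J_*$. Every quadratic operator maps $g$ into $\mathbb Cg\oplus\mathcal W$. Conversely, every $w\in\mathcal W$ equals $Gg$ for some Hermitian quadratic operator $G$.

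Since $e^{isG}g$ is Gaussian, differentiating its overlap with $\sigma$ at $s=0$ gives $\operatorname{Im}\langle g,\sigma w\rangle=0$. Applying this to $iw$ as well shows that $\sigma g\perp\mathcal W$. For $K\in\{P,T\}$, we therefore have
$$
\langle K(b)^\dagger g,\sigma g\rangle=\langle g,K(b)g\rangle\,\langle g,\sigma g\rangle .
$$
By Cauchy–Schwarz and (1),
$$
|\langle g,K(b)g\rangle|\le\tau^{-1/2}\|\sigma^{1/2}K(b)^\dagger g\|. \tag{6}
$$

**Step 2: Truncation.** Write $K(b)=\sum_jK_jc_j$, where $\|K_j\|^2=\sum_i|b_{ij}|^2$. Cauchy–Schwarz gives Yang's bound $\|K(b)v\|\le\|b\|_F\|N_J^{1/2}v\|$. Taking adjoints in each particle sector yields
$$
\|K(b)^\dagger v\|\le\|b\|_F\,\|(N_J+2)^{1/2}v\|. \tag{7}
$$
By (3) centered at $J_*$, and Lemma 1,
$$
\|(N_J+2)g\|\le d^2+2\sqrt2\,d+2\le6p.
$$
For $g'=(I-\Pi^J_{17p})g$, it follows from (5) that
$$
\|(N_J+2)^{1/2}g'\|^2=\langle g',(N_J+2)g\rangle\le6p\lambda .
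$$
Also $(I-\Pi)K(b)^\dagger g=(I-\Pi)K(b)^\dagger g'$. Hence (6) and (7) imply
$$
|\langle g,K(b)g\rangle|\le\tau^{-1/2}\Big(\|\Psi^\dagger K(b)^\dagger g\|+\sqrt{6p\lambda}\,\|b\|_F\Big). \tag{8}
$$

**Step 3: Spectral truncation.** Consider the Hermitian forms
$$
q_1(x)=\|c(x)\Psi\|_F^2,\qquad q_P(b)=\|P(b)\Psi\|_F^2,\qquad q_T(b)=\|T(b)\Psi\|_F^2 .
$$
Their entries are linear combinations of expectations of products of elementary operators. We estimate each form to operator-norm accuracy $\lambda$. On the orthogonal complement of the top $m$ estimated eigenvectors, the true form is then at most its $(m+1)$st eigenvalue plus $2\lambda$.

For $K\in\{P,T\}$, we construct a subspace $\mathcal S_K$ of dimension $O(\lambda^{-4})$ such that
$$
|\langle g,K(b)g\rangle|\le C\theta r\|b\|_F\qquad\text{for all }b\perp\mathcal S_K. \tag{9}
$$

By Lemma 3, the matrix of $q_P$ has Frobenius norm at most $\sqrt5E$. At most $5/\lambda^2$ of its eigenvalues exceed $\lambda E$. Let $\mathcal S_P$ be spanned by the top $\lceil5/\lambda^2\rceil$ estimated eigenvectors. Since $\|\Psi^\dagger K(b)^\dagger g\|^2\le q_K(b)$, inequality (8) gives (9) for $P$.

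For $T$, the relation $c_ic_k^\dagger=\delta_{ik}-c_k^\dagger c_i$ writes $q_T$ as the sum of two forms. The first is $\sum_iq_1(b_{i\cdot})\le\|b\|_F^2$. The second has Frobenius norm at most $\sqrt5E$, by Lemma 3. Thus at most $5/\lambda^2$ eigenvalues of $q_T$ exceed $1+\lambda E$. If $\lambda E\ge1$, the construction used for $P$ applies.

If $\lambda E<1$, then $\operatorname{tr}q_1\le E<1/\lambda$. Let $W$ be spanned by the top $\lceil\lambda^{-2}\rceil$ estimated eigenvectors of $q_1$, so that $q_1\le3\lambda$ on unit vectors of $W^\perp$. If the rows of $b$ lie in $W^\perp$, then
$$
\|\Psi^\dagger T(b)^\dagger g\|\le\sum_i\|c(b_{i\cdot})\Psi\|_F\,\|c_ig\|\le\sqrt{3\lambda}\,\|b\|_F\,d .
$$
So (9) holds for such $b$. Because $T(b)^\dagger=T(b^\dagger)$, it also holds when the rows of $b^\dagger$ lie in $W^\perp$. Let $\mathcal S_T$ consist of the matrices for which the rows of both $b$ and $b^\dagger$ lie in $W$. Its dimension is $(\dim W)^2$, and every $b\perp\mathcal S_T$ is an orthogonal sum of matrices of the two preceding types. This proves (9) for $T$.

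**Step 4: The subspace.** Normal ordering gives
$$
O_J(u)=T(b(u))+P(b'(u))+P(b'(u))^\dagger ,
$$
where $b$ and $b'$ are real-linear in $u$ and have Frobenius norm at most $C|u|$. Define
$$
U^\perp=\{u:\ b(u)\perp\mathcal S_T,\ b'(u)\perp\mathcal S_P\}.
$$
Then $\dim U=O(\lambda^{-4})$. For $u\in U^\perp$, (9) yields
$$
|\langle u,z\rangle|=|\langle g,O_J(u)g\rangle|\le C\theta r|u| .
$$
Choosing $\theta$ with $C\theta\le\delta/3$ completes the proof. ∎

### A.2 Proof of Proposition 2

Let $z_U$ be the projection of $z$ onto $U$. Put $u_*=z_U/|z_U|$, $X=J+ru_*$, and $M=64p$. Since $0\le r-d\le1/r\le\delta r/3$, Proposition 1 gives
$$
|X-J_*|\le|z-z_U|+(r-|z_U|)\le\delta r. \tag{10}
$$
By (3), $A(u)$ has degree one on the sphere.

**Step 1: $A(u)$ is a contraction.** Let $v(u)$ have degree below $t$ and values in $\mathcal H^J_{21p-2}$. Abbreviate $H=H_{J+ru}$ and $L=L_{J+ru}$. Since $(\sqrt{21}+1)^2<32$, Lemma 1 gives
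$$
[Hv]^2\le32p\,[Lv]^2\le(32p)^2[v]^2 .
$$
Consequently,
$$
[Av]^2=[v]^2-2[Lv]^2/M+[Hv]^2/M^2\le[v]^2 .
$$
As $t\le p$, we may apply these bounds $t$ times starting from $\Psi$. For every pseudo-expectation, including evaluation at $u_*$, we obtain
$$
\|\tilde{\mathbb E}\phi\|_F\le[\phi]\le1,\qquad \|(H_X/M)^t\Psi\|_F\le2^{-t}. \tag{11}
$$

**Step 2: The minimizer correlates with $\phi(u_*)$.** Let $p'=\lceil\delta^2p\rceil$ and $\Pi_0=\mathbf 1[H_X\le\delta^2M]$. Then $17p'\le\delta^2M$, so (10) and Lemma 2 give $\|(I-\Pi_0)g\|\le2^{-p'}$. Together with (5),
$$
\|\Pi_0\Psi\|_F\ge\|\sigma^{1/2}\Pi\,\Pi_0g\|\ge\sqrt\tau-2^{-p'}-2^{-p}\ge\sqrt\tau/2 .
$$
Since $t$ is even and $\delta^2t\ge2\ell$,
$$
\langle\Psi,\phi(u_*)\rangle\ge(1-\delta^2)^t\,\tau/4\ge\alpha .
$$

From now on, $\tilde{\mathbb E}$ is the pseudo-expectation found by the algorithm. Put $w=\tilde{\mathbb E}\phi$ and $\Delta=\operatorname{Re}\langle w-\alpha\Psi,\phi(u_*)-w\rangle$. The point $(1-s)w+s\phi(u_*)$ is feasible for $0\le s\le1$. Near-optimality and (11) therefore give
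$$
0\le\alpha^4/64+2s\Delta+4s^2 .
$$
Taking $s=\alpha^2/16$ shows that $\Delta\ge-\alpha^2/4$. Hence
$$
\operatorname{Re}\langle w,\phi(u_*)\rangle\ge\Delta+\alpha^2+\|w\|_F^2-\alpha\|w\|_F\ge\alpha^2/2. \tag{12}
$$

**Step 3: Remove the tail.** Write $\phi(u_*)=v_0+v_1$, where $v_0=\mathbf 1[H_X\le\delta M]\,\phi(u_*)$. For $x>\delta$, we have $(1-x)^{2t}\le(1-\delta)^{2t}+x^{2t}$. By (11),
$$
\|v_1\|_F\le(1-\delta)^t+2^{-t}\le\alpha^2/4 .
$$
Combining this with (12), and using that $A(u)$ is Hermitian,
$$
[A^tv_0]\ \ge\ \tilde{\mathbb E}\operatorname{Re}\langle\Psi,A^tv_0\rangle=\operatorname{Re}\langle w,v_0\rangle\ \ge\ \alpha^2/4\ \ge\ e^{-7\delta^2t}. \tag{13}
$$

Let $J'=\operatorname{round}(X)$ and $x=X-J'$. By (10), $|x|\le\delta r$. By (G1), $N_{J'}$ commutes with $H_X$. A joint unit eigenvector $v$ with $H_X$-eigenvalue at most $\delta M$ satisfies
$$
\|L_{J'}v\|\le\|L_Xv\|+|x|\le9\sqrt{\delta p}.
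$$
Thus $v_0\in\mathcal H^{J'}_{81\delta p}$.

**Step 4: Replace $A(u)$ by a scalar.** Put $y(u)=r(u-u_*)+x$, so that $J+ru=J'+y(u)$. Applying (3) at $J'$ gives $A(u)=a(u)+Z(u)$, where
$$
a(u)=1-\frac{|u-u_*|^2}{64}=\langle\bar u,\bar u_*\rangle,
$$
$$
-MZ(u)=N_{J'}+2r\langle u-u_*,x\rangle+|x|^2-2O_{J'}(y(u)).
$$
Let $v$ have degree below $t$ and values in $\mathcal H^{J'}_{82\delta p-2}$. On the sphere, $|x|^2-\langle u,x\rangle^2$ is a sum of squares of affine functions, so $[\langle u,x\rangle v]\le|x|[v]$. Applying Lemma 1 with $s\le3r$,
$$
M[Zv]\le\big(82\delta+4\delta+\delta^2+6\sqrt{82\delta}\big)\,p\,[v]\le M\sqrt\delta\,[v].
$$
Since $2t\le\delta p$, this bound applies up to $t$ times starting from a scalar multiple of $v_0$. The scalar $a$ commutes with $Z$, and $\|v_0\|_F\le1$. The binomial theorem gives
$$
[A^tv_0]\le\sum_{j=0}^t\binom tj\delta^{j/2}\,[a^{t-j}].
$$

Cauchy–Schwarz gives $[a^j]^2\le[a^{j-1}][a^{j+1}]$. Moreover, $[a^0]=1$ and $[a]\ge\tilde{\mathbb E}a\ge30/32$. The sequence $[a^j]$ is therefore positive and log-convex, so $[a^j]\le[a^t]^{j/t}$. It follows that
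$$
[A^tv_0]\le\big([a^t]^{1/t}+\sqrt\delta\big)^t.
$$
Comparing with (13), we find $[a^t]^{1/t}\ge1-2\sqrt\delta=1-\eta^2/60$. As $t\ge2/\delta^2$,
$$
\tilde{\mathbb E}\langle\bar u,\bar u_*\rangle^{2t}\ge(1-\eta^2/60)^{2t}\ge2(1-\eta^2/30)^{2t}.
$$

**Step 5: Round.** Apply Lemma 4 with $m=2t$. With probability at least $16^{-t}$, some matrix $S_i$ of that lemma satisfies $\bar u_*^\top S_i\bar u_*\ge1-\eta$. Since $S_i\succeq0$ has trace one,
$$
\|S_i-\bar u_*\bar u_*^\top\|_F^2\le2\eta.
$$
The off-diagonal block of this difference is $\frac{\sqrt{31}}{32}(\hat u_i-u_*)$, so $|\hat u_i-u_*|\le9\sqrt\eta$. Rounding to a nearest point of $\mathcal J$ at most doubles the distance to $J_*$. By (10), the output is within $2(9\sqrt\eta+\delta)r\le r/50$ of $J_*$.

**Step 6: Implementation.** In an orthonormal basis $(e_i)$ of $U$, write $A(u)=A_0+\sum_iu_iA_i$, with
$$
A_0=I-(N_J+p)/M,\qquad A_i=2rO_J(e_i)/M .
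$$
By Lemma 1, all these operators have norm at most one on $\mathcal H^J_{23p}$.

The objective is a convex quadratic function of $2^{O(\ell^2)}$ pseudo-moments, each of absolute value at most one. It therefore suffices to estimate the Gram entries
$$
\operatorname{tr}(\sigma\,\Pi A_{i_1}\cdots A_{i_j}\Pi),\qquad j\le2t,
$$
to accuracy $\zeta=2^{-C\ell^2}$. Each factor changes the particle number by at most two, so we may insert $\bar\Pi=\Pi^J_{21p}$ between consecutive factors.

Let $\bar A_i$ be $A_i$ with its eigenvalues clipped to $[-\Lambda,\Lambda]$. Then $\|\bar A_i\bar\Pi\|\le1$ and
$$
\|(A_i-\bar A_i)\bar\Pi\|\le\Lambda^{1-t}\|A_i^t\bar\Pi\|\le\Lambda^{1-t}.
$$
For a suitable $\Lambda=2^{O(\ell)}$, clipping changes each Gram entry by at most $\zeta/2$. The operators $\bar A_i/\Lambda$ are elementary, so estimates of accuracy $\zeta\Lambda^{-2t}/2=2^{-O(\ell^2)}$ suffice.

Finally, project the estimated Gram matrix onto the positive semidefinite cone. The resulting semidefinite program has size $2^{O(\ell^2)}$ and a bounded feasible set, with the uniform measure on the sphere as a strictly feasible point. It can be solved to the required accuracy in time $\mathsf T_\ell$. ∎

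### A.3 Proof of Part (a)

We show by induction that some $J\in\mathcal L$ satisfies $|J-J_*|^2\le R$. Initially this holds because $\mathcal J$ has diameter at most $\sqrt n$.

Consider one round, and let $J$ be such an element. If $|J-J_*|^2\le C_0\ell$, then $J$ itself is within $\sqrt s$ of $J_*$. Otherwise, Proposition 2 provides a candidate within $\sqrt R/50\le\sqrt s$, except with probability $\beta/(4n)$. For this candidate $J'$, Lemma 2 gives
$$
\operatorname{tr}(\sigma\Pi^{J'}_{18s})\ge(\sqrt\tau-2^{-s})^2\ge\tau/4 ,
$$
so it passes the test. By maximality, the new list has an element within $31\sqrt s\le\sqrt{R/2}$ of $J_*$.

To bound the list size $m$, let $\Pi_1,\dots,\Pi_m$ be the tested projectors of its members. Each satisfies $\operatorname{tr}(\sigma\Pi_i)\ge\tau/8$. Lemma 2 with $p=9s$ gives $\|\Pi_i\Pi_j\|\le2^{-9s}\le\tau/16$ for $i\ne j$. The norm of $\sum_i\Pi_i$ equals that of the block matrix $(\Pi_i\Pi_j)_{i,j}$. Hence
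$$
m\tau/8\le\Big\|\sum_i\Pi_i\Big\|\le1+m\tau/16,
$$
and $m\le16/\tau$.

There are at most $\log_2(2n)$ rounds. A union bound over the rounds and the estimates bounds the failure probability by $\beta/2$. ∎

### A.4 Proof of Part (b)

Set $p=2^{11}C_0\ell$, and apply the following procedure to each $J\in\mathcal L$. We analyze an element with $d^2\le p$. Here $E=O(\ell)$, and $|0\rangle$ denotes $g_J$.

Call $c(x)^\dagger$ with $\|x\|\le1$ a *linear factor*, and $E^{-1/2}P(b)^\dagger$ with $\|b\|_F\le1$ a *pair factor*. A *monomial* is a product of such factors applied to $|0\rangle$ that creates at most $E$ particles. The factors commute up to sign. By (7), each acts as a contraction within a monomial.

**Step 1: Some monomial is significant.** Write $g$ as in (G3), so that $s+2\sum_j\sin^2\theta_j=d^2\le p$. At most $p$ indices have $\sin^2\theta_j>1/2$. Expanding these factors produces at most $2^p$ terms, with coefficients bounded by one.

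The remaining factors multiply to $(\prod\cos\theta_j)\exp(P(b)^\dagger)$, where $\|b\|_F^2=\sum\tan^2\theta_j\le p$. Thus $\Pi g$ is a linear combination of monomials whose absolute coefficients sum to at most $2^pe^{\sqrt{pE}}\le e^{6p}$.

By (5), $\|\Psi^\dagger\Pi g\|\ge\sqrt\tau/2$. Some monomial $v$ therefore satisfies
$$
\|\Psi^\dagger v\|\ge\nu:=e^{-6p}\sqrt\tau/2 .
$$

**Step 2: Restrict to a known basis.** Put $\lambda=\nu^2/(12E^2)$ and $\kappa=\lceil E/\lambda\rceil=2^{O(\ell)}$. The forms $q_1$ and $q_P/E$ of Section A.1 have trace at most $E$. Estimate them to accuracy $\lambda$, and keep the top $\kappa$ eigenvectors of each. Both forms are at most $3\lambda$ on unit vectors in the orthogonal complements.

Replace the parameter of each factor of $v$, in turn, by its projection onto the retained span. Moving that factor to the front shows that each replacement changes $\Psi^\dagger v$ by at most $\sqrt{3\lambda}=\nu/(2E)$. There are at most $E$ factors, so the norm stays at least $\nu/2$.

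Now expand every factor in the retained eigenvectors. The coefficients of each expansion have $\ell_1$ norm at most $\sqrt\kappa$. Hence some monomial $v'$ built from these at most $2\kappa$ known factors satisfies
$$
\|\sigma^{1/2}v'\|=\|\Psi^\dagger v'\|\ge\nu\kappa^{-E/2}/2=2^{-O(\ell^2)}.
$$
Fill $E$ slots independently and uniformly with either a known factor or the identity. This produces $v'$ with probability at least $(2\kappa+1)^{-E}=2^{-O(\ell^2)}$.

**Step 3: Convert to a Gaussian state.** Write $v'=\pm\,G_0G_1\cdots G_m|0\rangle$, where $G_0$ is the product of the linear factors and $G_1,\dots,G_m$ are the pair factors. For independent uniform phases $\omega_i$, put
$$
\tilde h=G_0\exp\Big(\sum_{i=1}^m\omega_iG_i\Big)|0\rangle .
$$
By (G4), $\tilde h$ is a multiple of a Gaussian state $h$, and $\|\tilde h\|\le e^E$. Since the pair factors commute,
$$
\mathbb E(\bar\omega_1\cdots\bar\omega_m\tilde h)=\pm v'.
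$$
It follows that $\mathbb E\|\sigma^{1/2}h\|\ge e^{-E}\|\sigma^{1/2}v'\|=2^{-O(\ell^2)}$.

As $\|\sigma^{1/2}h\|\le1$, one trial gives $\langle h,\sigma h\rangle\ge2^{-O(\ell^2)}$ with probability $2^{-O(\ell^2)}$. Run $2^{O(\ell^2)}\log(1/\beta)$ trials, estimate their overlaps to accuracy $2^{-C\ell^2}$, and return the best. This fails with probability at most $\beta/2$. ∎

## B Proofs for Bounded-Extent Tomography

**Proof of Theorem 2.** Let $\ell$ be the least integer with $\tau=2^{-\ell}\le\varepsilon^2/(4k\xi)$. Let $\tau'=2^{-C\ell^2}$ be the guarantee in Theorem 1(b).

**Step 1: Boosting.** We use the ridge projections of [AD26]. Let $V$ have as columns the Gaussian states $h_1,\dots,h_m$ found so far, starting with $m=0$. Define
$$
Y=V(I+V^\dagger V)^{-1/2},\qquad B=(I+VV^\dagger)^{-1}=I-YY^\dagger .
$$
Both are contractions. The operator $I-B$ is a linear combination of the $h_ih_j^\dagger$, with coefficients bounded by one. Each $h_ih_j^\dagger$ is a product of two Gaussian unitaries and the vacuum projector. Thus $\sigma=B\rho B$ is accessible with overhead $\operatorname{poly}(m)$.

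Run the algorithm of Theorem 1 on $\sigma$, within its time bound, and estimate the overlap of its output $h$ to accuracy $\tau'/4$. If the estimate is at least $3\tau'/4$, append $h$ to $V$ and repeat. Otherwise, or if there is no output, stop.

By the Sherman–Morrison formula, appending $h$ decreases $\operatorname{tr}(\rho B)$ by
$$
\frac{\langle h,B\rho Bh\rangle}{1+\langle h,Bh\rangle}\ge\frac{\tau'}4 .
$$
Hence $m\le4/\tau'$. Give each round failure probability $\beta\tau'/10$. On termination, Theorem 1 implies
$$
\|\rho^{1/2}Bg'\|^2\le\tau\qquad\text{for every Gaussian state }g'. \tag{14}
$$

**Step 2: Compare with the model class.** By (14) and the triangle inequality, $\|\rho^{1/2}B\psi\|^2\le\xi(\psi)\tau$ for every $\psi$. For $\rho'\in\mathcal C(k,\xi)$, this gives
$$
\|\rho^{1/2}B\rho'^{1/2}\|_1\le\sqrt k\,\|\rho^{1/2}B\rho'^{1/2}\|_F\le\sqrt{k\xi\tau}\le\varepsilon/2 .
$$
Put $\Omega=Y^\dagger\rho Y$. Since $I=YY^\dagger+B$,
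$$
F(\rho,\rho')\le\|\rho^{1/2}YY^\dagger\rho'^{1/2}\|_1+\varepsilon/2=F(\Omega,Y^\dagger\rho'Y)+\varepsilon/2. \tag{15}
$$

**Step 3: Fit the coefficients.** Estimate the entries $\langle h_i,\rho h_j\rangle$ to obtain an $m\times m$ matrix $\hat\Omega\succeq0$ with $\|\hat\Omega-\Omega\|_1\le\varepsilon^2/64$. The Powers–Størmer inequality [PS70] states that $\|\hat\Omega^{1/2}-\Omega^{1/2}\|_F^2\le\|\hat\Omega-\Omega\|_1$. Therefore
$$
|F(\hat\Omega,\omega)-F(\Omega,\omega)|\le\varepsilon/8\qquad\text{whenever }\omega\succeq0,\ \operatorname{tr}\omega\le1 .
$$

Among such $\omega$ of rank at most $k$, Cauchy–Schwarz bounds $F(\hat\Omega,\omega)^2$ by the sum of the top $k$ eigenvalues of $\hat\Omega$. Equality holds for $\hat\omega$, the top-$k$ part of $\hat\Omega$ normalized to trace one. The matrix $Y^\dagger\rho'Y$ is one of the competitors, so (15) yields
$$
F(\rho,Y\hat\omega Y^\dagger)=F(\Omega,\hat\omega)\ge F(\rho,\rho')-3\varepsilon/4 .
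$$
The operator $Y\hat\omega Y^\dagger$ has trace at most one, so normalizing it cannot decrease the fidelity. Let $\hat\rho$ be the normalized operator. If $m=0$, $\hat\Omega=0$, or $Y\hat\omega Y^\dagger=0$, then the same bounds show that the optimum is below $\varepsilon$, and we output the vacuum. ∎

**Proof of Corollary 1.** Apply Theorem 2 with accuracy $\varepsilon^2/2$, and use $\frac12\|\rho-\hat\rho\|_1\le\sqrt{1-F(\rho,\hat\rho)^2}$. ∎

**Proof of Corollary 2.** Expand the evolution in a Dyson series around its quadratic part. Free evolutions and Majorana monomials are Gaussian unitaries. The term of order $j$ is therefore an integral of Gaussian states with total absolute weight at most $\Theta^j/j!$. Since $\sqrt{\xi(\cdot)}$ is a norm, $\xi(\psi)\le e^{2\Theta}$. Now apply Corollary 1. ∎

## C Lemmas

**Lemma 1 (Operator bounds).** Let $J\in\mathcal J$, and let $y(u)=ru+x$ with $r\ge0$ and $x\in\mathcal A$. Put $s=r+|x|$. Suppose that $v(u)$ has degree at most $2t-2$ and values in $\mathcal H^J_E$. For every degree-$4t$ pseudo-expectation on the unit sphere of a subspace of $\mathcal A$,
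$$
[L_{J+y}v]\le(\sqrt E+s)[v],
$$
$$
[H_{J+y}v]\le(\sqrt{E+2}+s)\,[L_{J+y}v],
$$
$$
[O_J(y)v]\le s\sqrt{E+2}\,[v].
$$
Taking $r=0$ and $v$ constant gives the corresponding ordinary norm bounds.

*Proof.* By (2), $\|D_uv\|^2=\|v\|^2$ on the sphere. Hence
$$
[D_yv]\le r[D_uv]+[D_xv]=s[v].
$$
Also, $E\|v\|^2-\|L_Jv\|^2=\|(E-N_J)^{1/2}v\|^2$ is a sum of squares, so $[L_Jv]\le\sqrt E\,[v]$. These two bounds hold up to degree $2t-1$ and give the first claim.

The polynomial $w=H_{J+y}v$ has degree at most $2t-1$ on the sphere and values in $\mathcal H^J_{E+2}$. Therefore
$$
[w]^2=\tilde{\mathbb E}\operatorname{Re}\langle L_{J+y}w,L_{J+y}v\rangle\le(\sqrt{E+2}+s)\,[w]\,[L_{J+y}v].
$$
Likewise, for $w=O_J(y)v$, identity (3) gives
$$
2[w]^2\le[L_Jw][D_yv]+[D_yw][L_Jv]\le2s\sqrt{E+2}\,[w][v].\qquad∎
$$

**Lemma 2 (Concentration of distance).** Let $J\in\mathcal J$, $X\in\mathcal A$, and $d=|X-J|$. Let $p\ge1$ be an integer.

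(a) If $d^2\le p$, then $\|\mathbf 1[H_X>17p]\,g_J\|\le2^{-p}$.

(b) If $X\in\mathcal J$ and $d^2\ge100p$, then $\|\Pi^X_{2p}\Pi^J_{2p}\|\le2^{-p}$.

*Proof.* By (3), $H_X-d^2=N_J-2O_J(X-J)$. By Lemma 1, its norm on $\mathcal H^J_{4p-2}$ is at most $\mu=4p+4d\sqrt p$. Thus $\|(H_X-d^2)^p\,\Pi^J_{2p}\|\le\mu^p$, which implies
$$
\big\|\mathbf 1[\,|H_X-d^2|>2\mu\,]\,\Pi^J_{2p}\big\|\le2^{-p}.
$$
In case (a), $d^2+2\mu\le17p$. In case (b), $d^2-2\mu\ge12p>2p$. ∎

**Lemma 3 (Theorem 1 in [Chr23]).** Every $N$-particle unit vector $\psi$ satisfies
$$
\sum_{i,j,k,l}\big|\langle\psi,c_i^\dagger c_j^\dagger c_kc_l\psi\rangle\big|^2\le5N^2 .
$$

These operators preserve particle number. By convexity, the bound $5E^2$ therefore holds for the entries $\operatorname{tr}(\Psi^\dagger c_i^\dagger c_j^\dagger c_kc_l\Psi)$, taken in the modes of $J$, whenever $\Psi\in\mathcal H^J_E$ and $\|\Psi\|_F\le1$.

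The last lemma is a version of the rounding theorem of [BKS15]. We include a proof of the form used above.

**Lemma 4 (Rounding).** Let $\tilde{\mathbb E}$ have degree $2m$, and let $\bar u$ be an affine function of $u$ with unit norm on the sphere. Suppose that a unit vector $v$ and a number $\eta\in(0,1)$ satisfy
$$
\tilde{\mathbb E}\langle\bar u,v\rangle^m\ge2(1-\eta^2/30)^m .
$$
For independent standard normal vectors $y_1,\dots,y_m$, put
$$
w_i=\prod_{j\le i}\langle y_j,\bar u\rangle^2,\qquad S_i=\tilde{\mathbb E}(w_i\bar u\bar u^\top)/\tilde{\mathbb E}w_i .
$$
With probability at least $4^{-m}$, some $0\le i<m$ satisfies $v^\top S_iv\ge1-\eta$.

*Proof.* Each $S_i$ is positive semidefinite with trace one, and $\tilde{\mathbb E}w_i=(y_i^\top S_{i-1}y_i)\,\tilde{\mathbb E}w_{i-1}$. In particular, the denominators are almost surely positive. Define
$$
\chi_i=|\langle y_i,v\rangle|\,(y_i^\top S_{i-1}y_i)^{1/2}.
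$$
Cauchy–Schwarz for $\tilde{\mathbb E}$ gives
$$
\tilde{\mathbb E}\langle\bar u,v\rangle^m=\mathbb E\Big(\prod_i\langle y_i,v\rangle\ \tilde{\mathbb E}\prod_i\langle y_i,\bar u\rangle\Big)\le\mathbb E\prod_i\chi_i. \tag{16}
$$

Condition on $y_1,\dots,y_{i-1}$. Write $S=S_{i-1}$, $a=|\langle y_i,v\rangle|$, and $b=(y_i^\top Sy_i)^{1/2}$. Gaussian moment identities and convexity give
$$
\mathbb Ea^2=\mathbb Eb^2=1,\qquad \mathbb Ea^4=3,\qquad \mathbb Ea^2b^2=1+2v^\top Sv\le3,\qquad \mathbb Ea^6,\ \mathbb Eb^6\le15 .
$$
If $v^\top Sv<1-\eta$, then
$$
2\eta\le\mathbb E\,a^2(a^2-b^2)\le\big(\mathbb E(a-b)^2\big)^{1/2}\big(\mathbb E\,a^4(a+b)^2\big)^{1/2}\le\big(60\,\mathbb E(a-b)^2\big)^{1/2}.
$$
In that case,
$$
\mathbb E\chi_i=1-\tfrac12\mathbb E(a-b)^2\le1-\eta^2/30.
$$

Let $\mathcal E$ be the event in the statement. Successive conditioning shows that
$$
\mathbb E\Big(\mathbf 1_{\mathcal E^c}\prod_i\chi_i\Big)\le(1-\eta^2/30)^m,\qquad \mathbb E\prod_i\chi_i^2\le3^m .
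$$
Together with (16) and the hypothesis, these give
$$
(1-\eta^2/30)^m\le\mathbb E\Big(\mathbf 1_{\mathcal E}\prod_i\chi_i\Big)\le\big(3^m\,\mathbb P(\mathcal E)\big)^{1/2}.
$$
Hence $\mathbb P(\mathcal E)\ge4^{-m}$. ∎
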